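\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\lss}{\lesssim_{\ast}}
\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divv}{div}

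\title[An adaptive method for pointwise errors]{Instance optimality of an adaptive finite element method for pointwise errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, an adaptive finite element method for Poisson's equation is proven to be instance optimal in the {\em maximum norm} up to one logarithmic factor, and in H\"older norms of small order without such a factor.
The method combines the classical pointwise residual indicators and maximum marking with the bisection of blocks of a fixed size.
The result holds for every marking parameter and polynomial degree, and on every Lipschitz polytope in any dimension.
\end{abstract}

\maketitle

\section{Introduction}
In this paper, we prove optimal convergence of an adaptive finite element method ({\bf afem}) that controls the {\em pointwise} error.
A posteriori estimators for this error have been available for thirty years. To our knowledge, it has remained open whether a method that is steered by them attains the best possible rates in the maximum norm.
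We show that it does, up to a logarithm, when the partitions are refined in blocks that contain a bounded number of simplices.

The result is not restricted to particular approximation classes. {\em Every} iterate is compared with the best approximation from {\em all} partitions that can be created with a proportional number of bisections.
The domain need not be convex, no coarsening is applied, and the marking parameter is arbitrary.

\subsection{Adaptive finite element methods, and the control of pointwise errors}
For the energy norm, optimal rates were established in \cite{BDD04,Ste07,CKNS08}, and instance optimality in two dimensions in \cite{DKS16}.
Recently, optimal rates have been obtained for bulk chasing with any parameter (\cite{DS26}), and for the standard maximum marking strategy (\cite{Li26}).

Less is known for other norms.
Optimal rates for the $L_2$-error on convex domains were shown in \cite{DS11}, for a method that keeps the partitions mildly graded, and local energy errors were treated in \cite{Dem16}.
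The closest result that we know of is \cite{Gan26}, which deals with $W^{1,q}$-norms and bulk chasing.
Such norms contain a gradient. With elements of degree $p$ in $n$ dimensions they allow the rate $p/n$, whereas in the maximum norm the rate $(p+1)/n$ is at stake.

Residual estimators for the maximum norm were introduced in \cite{Eri94,Noc95}, and developed further in \cite{DDP00,DG12,DK16}.
They are efficient up to data oscillation, and reliable up to a logarithm.
These properties do not tell how many simplices an adaptive loop will create.

Let $E(N)$ be the smallest sum of the maximum norm error and the data oscillation that can be achieved with $N$ bisections, and let $u_\ell$ be the approximation to the solution of $-\Delta u=f$ that the {\bf afem} has produced after $N_\ell$ bisections of blocks.
In Theorem~\ref{main} we show that, for some constant $c>0$,
\begin{equation}\label{intro}
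\|u-u_\ell\|_{L_\infty(\Omega)}\lesssim E(cN_\ell)\,\log\Big(2+\frac{\|f\|_{L_\infty(\Omega)}}{E(cN_\ell)}\Big).
\end{equation}
In particular, whenever $E(N)={\mathcal O}(N^{-s})$, the error is ${\mathcal O}(N_\ell^{-s}\log N_\ell)$.
In H\"older norms the corresponding estimate holds without the logarithm.

\subsection{Pollution of the indicators}
Best approximation in the maximum norm is a local matter, and bisecting wherever the local best approximation error is large gives optimal partitions (cf.~\cite{BDDP02}).
The Galerkin solution, however, is defined globally.
An indicator might be large only because of errors that are made elsewhere, and then the refinement that it triggers is wasted.

In the energy norm this pollution is accounted for by orthogonality.
For $n=2$, pointwise indicators scale in the same way as energy indicators. For $n\geq 3$ they differ by a factor $h^{1-n/2}$, which varies without bound over an adaptively refined partition.
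Pointwise a priori estimates do not fill the gap. Classically they concern quasi-uniform partitions (\cite{SW77,Sch98}), and their extension to mildly graded partitions in \cite{DLSW12} is for convex domains.

\subsection{A fixed number of additional levels}
The additional levels in our remedy are taken from the adaptive wavelet method of Rekatsinas and Stevenson (\cite[\S5.2, App.~A]{RS18}).
They measure a residual in a dual norm by testing it against functions on all scales that have just {\em one vanishing moment}.
To an arbitrary locally refined partition they add a {\em fixed number $k$ of levels}.
This multiplies the number of unknowns by a constant, and what remains unresolved is at most a multiple of $2^{-k/2}$ times the quantity that is being estimated. Being relative, this error can be absorbed.

We use such levels to obtain mildly graded partitions for the Galerkin solution.
Given a partition $\cT$, we solve on the partition that has $k$ additional levels, and we test the error $e$ against functions with one vanishing moment. In other words, we measure its mean oscillation on balls.
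Let $\bar\eta(T)$ be the root mean square of the indicators inside $T\in\cT$, and let $B_T$ be a ball around $T$ of comparable size. In outline, we prove that
\begin{align*}
\bar\eta(T)&\lesssim \text{local approximation error}+2^{-k}\times\text{mean oscillation of $e$ on $B_T$},
\end{align*}
and that for some $\sigma>0$ this mean oscillation is at most a multiple of
$$
2^{(1-\sigma)k}\max_{T'\in\cT}\,(\text{weight that decays away from $T$})\times\bar\eta(T').
$$
So the pollution has relative size $2^{-\sigma k}$. It follows that close to each marked simplex the solution or the data is really hard to approximate, and a counting argument gives \eqref{intro}.

Several other ingredients are known. The combination of local energy estimates, duality and decaying weights goes back to \cite{NS74,SW77,Sch98}, and discrete Caccioppoli inequalities on general partitions can be found in \cite{DGS11}.
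Mean oscillations were used in finite element analysis in \cite{Dol99}.
Our blocks play the role of the mild grading in \cite{Eri94,DS11,DLSW12}.

\subsection{Layout of the paper}
Sect.~\ref{Ssetting} collects the facts about bisection and elliptic regularity that we use.
In Sect.~\ref{Safem}, the {\bf afem} and the main theorem are formulated.
In Sect.~\ref{Sscales}, the error is bounded on all scales in terms of the indicators.
In Sect.~\ref{Slocal}, the pollution is absorbed, and in Sect.~\ref{Sproof} the proof of the theorem is completed.
A decay estimate for the dual problem is deferred to Appendix~\ref{Sdecay}.

\section{Partitions and regularity}\label{Ssetting}
For $n\geq2$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain that has a conforming partition $\cT_0$ into closed $n$-simplices.
Given $f\in L_\infty(\Omega)$, let $u\in H^1_0(\Omega)$ solve
\begin{equation}\label{poisson}
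\langle\nabla u,\nabla v\rangle=\langle f,v\rangle\quad(v\in H^1_0(\Omega)),
\end{equation}
where $\langle\,,\,\rangle$ is the $L_2(\Omega)$ inner product. We fix a polynomial degree $p\geq1$.

\begin{notation}
Constants hidden in $\lesssim$, $\gtrsim$ and $\eqsim$ depend only on $\cT_0$, $p$, and the exponent $\gamma$ that will be introduced in Sect.~\ref{Safem}.
Those hidden in $\lss$ may additionally depend on the parameters $k$ and $\theta$ of the method.

Functions from $H^1_0(\Omega)$ are extended by zero to $\R^n$.
Balls $B=B(x,R)\subset\R^n$ have their center in $\overline\Omega$ and a radius $R\lesssim1$, and $aB:=B(x,aR)$.
With $w_B$ being the mean of $w$ over $B$, its {\em mean oscillation} is
$$
\mo(w,B):=|B|^{-1/2}\|w-w_B\|_{L_2(B)}.
$$
\end{notation}

For $B\subset B'$ with $|B|\eqsim|B'|$, it holds that
\begin{equation}\label{nested}
\mo(w,B)+|w_B-w_{B'}|\lesssim\mo(w,B').
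\end{equation}
If $\frac12B$ meets $\partial\Omega$, then $|B\setminus\Omega|\gtrsim|B|$, and so
\begin{equation}\label{bdry}
|B|^{-1/2}\|w\|_{L_2(B)}\lesssim\mo(w,B)\quad(w\in H^1_0(\Omega)).
\end{equation}

\subsection{Bisection}
We use newest vertex bisection in the $n$-dimensional form of \cite{Ste08}, and assume that $\cT_0$ satisfies the matching condition from \cite[\S4]{Ste08}.
The descendants of the simplices from $\cT_0$ form a binary forest. For such a simplex $T$ of generation $\gen(T)$, we set $h_T:=2^{-\gen(T)/n}\eqsim\diam T$.
Let $\TT$ be the set of the conforming partitions that can be created from $\cT_0$.
For $T\in\cT\in\TT$, let $\omega_\cT(T)$ be the union of the simplices from $\cT$ that touch $T$.
For $\cM\subset\cT$, let $\mathtt{refine}[\cT,\cM]$ be the coarsest refinement of $\cT$ in $\TT$ in which all $T\in\cM$ are bisected.
We need the following facts.
\begin{itemize}
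\item[(b1)] The partitions from $\TT$ are uniformly shape regular. Since $\Omega$ is Lipschitz, $T,T'\in\cT$ either touch, in which case $h_T\eqsim h_{T'}$, or they satisfy $\dist(T,T')\gtrsim\max(h_T,h_{T'})$. In particular,
\begin{equation}\label{lip}
h_{T'}\lesssim h_T+\dist(T,T')\quad(T,T'\in\cT).
\end{equation}
\item[(b2)] For each $T'$ that is newly created by $\mathtt{refine}[\cT,\cM]$, there is a $T\in\cM$ with $\gen(T')\leq\gen(T)+1$ and $\dist(T,T')\lesssim h_{T'}$ (\cite[Thms.~5.1, 5.2]{Ste08}).
\item[(b3)] If $\cT_{j+1}=\mathtt{refine}[\cT_j,\cM_j]$ for $0\leq j<\ell$, then $\#\cT_\ell-\#\cT_0\lesssim\sum_{j<\ell}\#\cM_j$ (\cite{BDD04}, \cite[Thm.~6.1]{Ste08}).
\end{itemize}

\begin{definition}
For $\cT\in\TT$ and $k\in\N_0$, let $\cT^{[k]}$ be the coarsest refinement of $\cT$ in $\TT$ such that $h_t\leq2^{-k}h_T$ whenever $\cT^{[k]}\ni t\subset T\in\cT$.
\end{definition}

This partition is found by calling $\mathtt{refine}$ for the simplices that violate the inequality, until none are left.

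\begin{lemma}\label{lemk}
For $\cT^{[k]}\ni t\subset T\in\cT$, it holds that $h_t\eqsim2^{-k}h_T$. If $\cT'\in\TT$ refines $\cT$, then $(\cT')^{[k]}$ refines $\cT^{[k]}$.
\end{lemma}

\begin{proof}
Let $k>0$. By (b2), there is a violating simplex $t'\subset T'\in\cT$ with $\gen(t)\leq\gen(t')+1\leq\gen(T')+nk$ and $\dist(t,t')\lesssim h_t$.
So \eqref{lip} gives $h_T\lesssim h_{T'}+h_t\lesssim2^kh_t$.
The second statement follows from the minimality of $\cT^{[k]}$.
\end{proof}

We refer to the simplices from $\cT$ as {\em blocks}. Each of them consists of $\eqsim2^{nk}$ simplices from $\cT^{[k]}$.

\subsection{Local regularity}
Let $\Sigma$ be the union of the $(n-2)$-dimensional faces of $\cT_0$ that lie on $\partial\Omega$.
There are constants $\alpha\in(0,1)$, $q>2$ and $c_0>0$, depending only on $\cT_0$, such that the following holds for all $w\in H^1_0(\Omega)$ and $B=B(x,R)$.
Norms of right-hand sides, and of second derivatives, are taken over the part of the ball that lies in $\Omega$.
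\begin{itemize}
\item[(r1)] If $-\Delta w=g+\divv G$ in $\Omega\cap2B$, then
$$
R^\alpha|w|_{C^\alpha(B)}\lesssim\mo(w,2B)+R^2\|g\|_{L_\infty(2B)}+R\|G\|_{L_\infty(2B)}.
$$
\item[(r2)] If $-\Delta w=g$ in $\Omega\cap2B$, then
$$
\|\nabla w\|_{L_q(B)}\lesssim R^{n/q-n/2}\big(\|\nabla w\|_{L_2(2B)}+R\|g\|_{L_2(2B)}\big).
$$
\item[(r3)] If $-\Delta w=g$ in $\Omega\cap2B$, and $R\leq c_0\dist(x,\Sigma)$, then
$$
\|D^2w\|_{L_2(B)}\lesssim R^{-1}\|\nabla w\|_{L_2(2B)}+\|g\|_{L_2(2B)}.
$$
\end{itemize}
Here (r1) is the scaled H\"older estimate in the interior and at a boundary that satisfies an exterior cone condition (\cite[Thms.~8.24, 8.25, 8.29]{GT01}).
If $\frac32B\subset\Omega$, it is applied to $w-w_{2B}$. Otherwise $|2B\setminus\Omega|\gtrsim|B|$, and one argues as for \eqref{bdry}.
Statement (r2) is Meyers' estimate (\cite{Mey63}, \cite[Ch.~V]{Gia83}).
In (r3), for $c_0$ sufficiently small the ball $2B$ meets at most one boundary facet, and the statement is the interior $H^2$-estimate after an odd reflection.

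From (r1) we have $|u|_{C^\alpha(\R^n)}\lesssim\|f\|_{L_\infty(\Omega)}$. We set
$$
\sigma:=\tfrac12-\tfrac1q\in(0,\tfrac12).
$$

\section{The adaptive finite element method ({\bf afem})}\label{Safem}
We fix $\gamma\in[0,\alpha)$, and measure errors in the norm
$$
\|w\|_{(\gamma)}:=\begin{cases}\|w\|_{L_\infty(\Omega)}&\text{when }\gamma=0,\\ |w|_{C^\gamma(\overline\Omega)}&\text{when }\gamma>0.\end{cases}
$$
For $\cF\in\TT$, let $V(\cF)\subset H^1_0(\Omega)$ be the space of the continuous piecewise polynomials of degree $p$, and let $u_\cF\in V(\cF)$ be the Galerkin approximation to $u$.
With $[\partial_\nu v]$ being the jump of the normal derivative, the classical pointwise indicators are
\begin{equation}\label{indicator}
\eta(v,t):=h_t^2\|f+\Delta v\|_{L_\infty(t)}+h_t\|[\partial_\nu v]\|_{L_\infty(\partial t\setminus\partial\Omega)}\quad(t\in\cF).
\end{equation}

\begin{algorithm}[{\bf afem}]\label{alg}
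Let $k\in\N_0$ and $\theta\in(0,1]$. For $\ell=0,1,\ldots$ do the following.
\begin{itemize}
\item[(G)] Compute the Galerkin approximation $u_\ell\in V(\cT_\ell^{[k]})$.
\item[(E)] Compute $\eta_\ell:=\max\{h_t^{-\gamma}\eta(u_\ell,t)\colon t\in\cT_\ell^{[k]}\}$. Stop if $\eta_\ell=0$.
\item[(M)] Select some, but at least one, of the $t\in\cT_\ell^{[k]}$ with $h_t^{-\gamma}\eta(u_\ell,t)\geq\theta\eta_\ell$. Let $\cM_\ell\subset\cT_\ell$ be the set of the blocks that contain a selected $t$.
\item[(R)] Set $\cT_{\ell+1}:=\mathtt{refine}[\cT_\ell,\cM_\ell]$.
\end{itemize}
\end{algorithm}

For $k=0$ this is the usual method with maximum marking. For any $k$, the finite element spaces are nested, and $\dim V(\cT_\ell^{[k]})\lesssim2^{nk}\#\cT_\ell$.

As a benchmark, we define the {\em total error} of $\cT\in\TT$ by
$$
\cE(\cT):=\min_{v\in V(\cT)}\|u-v\|_{(\gamma)}+\max_{T\in\cT}\,h_T^{2-\gamma}\min_{\pi\in\cP_{p-1}}\|f-\pi\|_{L_\infty(T)},
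$$
and for $N\geq0$ we set
$$
E(N):=\min\{\cE(\cT)\colon\cT\in\TT,\ \#\cT-\#\cT_0\leq N\}.
$$
No block structure or grading is imposed on the competing partitions.
Since $u\in C^\alpha(\overline\Omega)$ and $\gamma<\alpha$, interpolation on uniform partitions shows that $E(N)\to0$ for $N\to\infty$.

\begin{theorem}\label{main}
There is a $k_0$, depending only on $\cT_0$, $p$ and $\gamma$, with the following property.
For each $k\geq k_0$ and $\theta\in(0,1]$ there is a $c>0$, independent of $f$, such that with
$$
E_\ell:=E\big(c\,(\#\cT_\ell-\#\cT_0)\big)
$$
all iterates of the {\bf afem} satisfy $\eta_\ell\lss E_\ell$. Moreover, for $\gamma>0$,
\begin{equation}\label{mainH}
|u-u_\ell|_{C^\gamma(\overline\Omega)}\lss E_\ell,
\end{equation}
and for $\gamma=0$,
\begin{equation}\label{mainI}
\|u-u_\ell\|_{L_\infty(\Omega)}\lss E_\ell\log\Big(2+\frac{\|f\|_{L_\infty(\Omega)}}{E_\ell}\Big),\qquad\sup_B\,\mo(u-u_\ell,B)\lss E_\ell.
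\end{equation}
\end{theorem}

If $E_\ell=0$, then the right-hand sides should be read as zero. The proof will be given in Sect.~\ref{Sproof}.

\begin{remark}
The data oscillation in $\cE(\cT)$ vanishes when $f$ is a polynomial of degree $p-1$ on each simplex from $\cT_0$.
When $f$ is in $W^{p-1,\infty}$ on each of them, already on uniform partitions it decays at the rate $(p+1-\gamma)/n$, which is the rate of approximation for smooth solutions.
\end{remark}

\begin{remark}
For $p=1$, the Galerkin solution can lose a logarithm against the best approximation even on uniform partitions (\cite{Hav84}).
We do not claim that the logarithm in \eqref{mainI} is sharp for the partitions that are generated by the {\bf afem}.

It can be removed from the size of the {\em output} by a single coarsening step.
Let $I_\cT$ be the Lagrange interpolator onto $V(\cT)$, and let $L$ be its Lebesgue constant.
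Given $\eps>0$, put $\eps':=\eps/(4+4L)$, and run the {\bf afem} until Proposition~\ref{reliable} guarantees that $\|u-u_\ell\|_{L_\infty(\Omega)}\leq\eps'$.
Starting from $\cT=\cT_0$, repeatedly refine the $T\in\cT$ with $\|u_\ell-I_\cT u_\ell\|_{L_\infty(T)}>\eps/2$.
Let $\cT_*\in\TT$ be any partition for which $V(\cT_*)$ contains a function within distance $\eps'$ of $u$.
On a $T$ that lies inside a simplex from $\cT_*$, the interpolation error is at most $2(1+L)\eps'=\eps/2$. So by induction $\cT_*$ refines each $\cT$.
The process ends with $\|u-I_\cT u_\ell\|_{L_\infty(\Omega)}\leq\eps$ and $\#\cT\leq\#\cT_*$.
\end{remark}

\section{Testing the error on all scales}\label{Sscales}
In this section and the next one, let $\cT\in\TT$ and $k\in\N_0$, and write
$$
\cF:=\cT^{[k]},\quad e:=u-u_\cF,\quad\eta(t):=\eta(u_\cF,t),\quad\eta:=\max_{t\in\cF}h_t^{-\gamma}\eta(t).
$$
For a block $T\in\cT$, we set
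$$
\bar\eta(T):=\Big(|T|^{-1}\sum_{\cF\ni t\subset T}|t|\,\eta(t)^2\Big)^{1/2}.
$$
We fix $\beta:=\frac12(\alpha+\gamma)$, so that $\gamma<\beta<\alpha$.

Integration by parts and the trace inequality in $L_1$ give
\begin{equation}\label{residual}
|\langle\nabla e,\nabla\psi\rangle|\lesssim\sum_{t\in\cF}\eta(t)\big(h_t^{-2}\|\psi\|_{L_1(t)}+h_t^{-1}\|\nabla\psi\|_{L_1(t)}\big)\quad(\psi\in H^1_0(\Omega)).
\end{equation}
In the next estimate, it is essential that the power of $2^k$ is less than one.

\begin{proposition}\label{dual}
For $x\in T_x\in\cT$ and $R\geq h_{T_x}$, it holds that
$$
\mo(e,B(x,R))\lesssim2^{(1-\sigma)k}\max_{T\in\cT}\Big(\frac{R}{R+\dist(x,T)}\Big)^{\beta}\,\bar\eta(T).
$$
\end{proposition}

\begin{proof}
Write $B:=B(x,R)$, and assume that $\mo(e,B)>0$.
Let $\phi:=(e-e_B)/(|B|\mo(e,B))$ on $B$, and $\phi:=0$ elsewhere.
Then $\int_B\phi=0$, $\|\phi\|_{L_2(B)}=|B|^{-1/2}$, and $\int_Be\phi=\mo(e,B)$.
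Let $z\in H^1_0(\Omega)$ solve $-\Delta z=\phi$ in $\Omega$.
We introduce the $1$-Lipschitz functions
\begin{equation}\label{weights}
\varrho(y):=R+|y-x|,\qquad\delta(y):=\min(\varrho(y),\dist(y,\Sigma)),
\end{equation}
and for $j\in\N_0$ we set
\begin{equation}\label{defW}
W:=\delta^{-\sigma}|\nabla z|+\delta^{1-\sigma}|D^2z|,\qquad A_j:=\{y\in\Omega\colon2^jR\leq\varrho(y)<2^{j+1}R\}.
\end{equation}

Let $\psi$ be the difference of $z$ and its piecewise linear Scott--Zhang interpolant w.r.t.\ $\cF$ (\cite{SZ90}), and let $\omega_t:=\omega_\cF(t)$. Then $\psi\in H^1_0(\Omega)$, and
$$
h_t^{-1}\|\psi\|_{L_2(t)}+\|\nabla\psi\|_{L_2(t)}\lesssim\min\big(\|\nabla z\|_{L_2(\omega_t)},\,h_t\|D^2z\|_{L_2(\omega_t)}\big).
$$
Put $\delta_t:=h_t+\max_t\delta$.
If $\delta\geq h_t$ on $\omega_t$, then $\delta\eqsim\delta_t$ on $\omega_t$, and we use the second entry of the minimum.
Otherwise $\delta\lesssim h_t\eqsim\delta_t$ on $\omega_t$, and we use the first one.
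In both cases we obtain the bound $h_t\delta_t^{\sigma-1}\|W\|_{L_2(\omega_t)}$.

For $t\subset T\in\cT$, Lemma~\ref{lemk} shows that $\max_T\delta\lesssim2^k\delta_t$, and so
$$
|T|^{1/2}\delta_t^{\sigma-1}\lesssim2^{(1-\sigma)k}\|\delta^{\sigma-1}\|_{L_2(T)}.
$$
Galerkin orthogonality, \eqref{residual}, and the Cauchy--Schwarz inequality inside each block now yield
\begin{equation}\label{blocksum}
\begin{split}
\mo(e,B)=\langle\nabla e,\nabla\psi\rangle&\lesssim\sum_{t\in\cF}\eta(t)|t|^{1/2}\delta_t^{\sigma-1}\|W\|_{L_2(\omega_t)}\\
&\lesssim2^{(1-\sigma)k}\sum_{T\in\cT}\bar\eta(T)\,\|\delta^{\sigma-1}\|_{L_2(T)}\|W\|_{L_2(\omega_\cT(T))}.
\end{split}
\end{equation}

Let $\varrho_T:=R+\dist(x,T)$. From \eqref{lip} and $R\geq h_{T_x}$ we have $h_T\lesssim\varrho_T$.
So $\varrho\eqsim\varrho_T$ on $T$, and therefore also on $\omega_\cT(T)$.
Consider the blocks with $2^jR\leq\varrho_T<2^{j+1}R$. Their patches have bounded overlap, and they are covered by the shells $A_i$ with $|i-j|\lesssim1$.
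By the Cauchy--Schwarz inequality and Proposition~\ref{decay}, the sum of $\|\delta^{\sigma-1}\|_{L_2(T)}\|W\|_{L_2(\omega_\cT(T))}$ over these blocks is $\lesssim2^{-\alpha j}$.
For each of them, $\bar\eta(T)$ is at most a multiple of $2^{\beta j}$ times the maximum in the statement.
Since $\beta<\alpha$, summation over $j$ in \eqref{blocksum} completes the proof.
\end{proof}

Taking $k=0$, we find upper bounds for the error that are valid on every partition.
For $n\leq3$, the maximum norm bound is known (\cite{DG12,DK16}).

\begin{proposition}\label{reliable}
For any $\cF\in\TT$, it holds that
\begin{itemize}
\item[(a)] $\mo(e,B(x,R))\lesssim R^\gamma\eta$ for all balls $B(x,R)$;
\item[(b)] $|e|_{C^\alpha(t)}\lesssim h_t^{\gamma-\alpha}\eta$ for all $t\in\cF$;
\item[(c)] $\|e\|_{(\gamma)}\lesssim\eta$ when $\gamma>0$, and $\|e\|_{(0)}\lesssim(1+|\log\min_{t\in\cF}h_t|)\,\eta$ when $\gamma=0$.
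\end{itemize}
\end{proposition}

\begin{proof}
Let $x\in t\in\cF$. For $R\geq h_t$ and $t'\in\cF$, \eqref{lip} gives $\eta(t')\lesssim(R+\dist(x,t'))^\gamma\eta$.
So for these $R$, (a) follows from Proposition~\ref{dual} with $\cT=\cF$ and $k=0$.

By (b1), there is a ball $B=B(x,r)$ with $h_t\eqsim r\leq h_t/2$ and $\Omega\cap2B\subset\omega_\cF(t)$.
By \eqref{residual} and the Hahn--Banach theorem, on $\Omega\cap2B$ we can write $-\Delta e=g+\divv G$ with $h_t^2\|g\|_{L_\infty}+h_t\|G\|_{L_\infty}\lesssim h_t^\gamma\eta$.
From (r1), \eqref{nested}, and the case $R=h_t$ of (a), we infer that $|e|_{C^\alpha(B)}\lesssim h_t^{\gamma-\alpha}\eta$.
Since $t$ is convex, this gives (b). Together with \eqref{nested}, it also shows that
\begin{equation}\label{small}
\mo(e,B(x,R))\lesssim(R/h_t)^\alpha h_t^\gamma\eta\quad(R\leq h_t),
\end{equation}
which completes the proof of (a).

Since $e$ is continuous, \eqref{nested} gives
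$$
|e(x)-e_{B(x,R)}|\lesssim\sum_{j\geq0}\mo(e,B(x,2^{-j}R)).
$$
For $\gamma>0$ this is $\lesssim R^\gamma\eta$. Comparing $e(x)$ and $e(x')$ with $e_{B(x,2|x-x'|)}$ proves (c) in this case.
For $\gamma=0$ we take $R=2\diam\Omega$, so that $|e_{B(x,R)}|\lesssim\eta$ by \eqref{bdry} and (a).
The sum has ${\mathcal O}(1+|\log h_t|)$ terms with $2^{-j}R>h_t$, each of them being $\lesssim\eta$. By \eqref{small}, the remaining terms add up to $\lesssim\eta$.
\end{proof}

\section{Localization of the marked blocks}\label{Slocal}
For $T\in\cT$ with barycenter $x_T$, let $B_T:=B(x_T,R_T)$ with $R_T:=C_0h_T$. The constant $C_0\geq1$ is chosen such that $\omega_\cT(T)\subset\frac12B_T$.

\begin{definition}
We call $v\in H^1_0(\Omega)\cap C(\overline\Omega)$ {\em admissible for} $T\in\cT$ when it is a polynomial of degree $p$ on each $t\in\cF$ with $t\subset\omega_\cT(T)$. For such $v$, we set
\begin{align*}
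&\err(v,T):=\mo(u-v,B_T)\\
&\qquad+\max_{\cF\ni t\subset\omega_\cT(T)}\Big(\max_t(u-v)-\min_t(u-v)+h_t^2\min_{\pi\in\cP_{p-1}}\|f-\pi\|_{L_\infty(t)}\Big).
\end{align*}
\end{definition}

Note that $\err(v,T)$ does not involve the Galerkin solution.

\begin{lemma}\label{local}
If $v$ is admissible for $T\in\cT$, then
$$
\bar\eta(T)\lesssim\err(v,T)+2^{-k}\mo(e,B_T).
$$
\end{lemma}

\begin{proof}
Write $\omega:=\omega_\cT(T)$ and $\epsilon:=\err(v,T)$.
Let $\psi\in H^1_0(\Omega)$ be supported in $\omega$, and piecewise polynomial of some fixed degree w.r.t.\ $\cF$.
On each $t$ we subtract a constant from $u-v$, move both derivatives to $\psi$, and apply inverse inequalities. This gives
\begin{equation}\label{parts}
|\langle\nabla(u-v),\nabla\psi\rangle|\lesssim\epsilon\sum_{t\in\cF}h_t^{-1}\|\nabla\psi\|_{L_1(t)}.
\end{equation}

First we bound the indicators of $v$ by the usual bubble function argument (\cite{Noc95}).
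For $t\subset\omega$, let $\pi$ be the best approximation to $f$ on $t$, and take for $\psi$ the product of $\pi+\Delta v$ and the bubble of $t$.
Then $\|\pi+\Delta v\|_{L_\infty(t)}\|\psi\|_{L_1(t)}\lesssim\int_t(\pi+\Delta v)\psi$, and so \eqref{parts} gives $h_t^2\|f+\Delta v\|_{L_\infty(t)}\lesssim\epsilon$.
For an interior facet of $t\subset T$, take for $\psi$ the product of its bubble and a polynomial extension of $[\partial_\nu v]$. The previous bound and \eqref{parts} then give $h_t\|[\partial_\nu v]\|_{L_\infty}\lesssim\epsilon$ on that facet. Thus
\begin{equation}\label{eff}
\eta(v,t)\lesssim\epsilon\quad(\cF\ni t\subset T).
\end{equation}

Next we estimate $w:=v-u_\cF-\kappa$, where $\kappa:=0$ if $T$ touches $\partial\Omega$, and $\kappa:=(v-u_\cF)_{B_T}$ otherwise.
Let $\chi$ be the continuous piecewise linear function w.r.t.\ $\cT$ that is $1$ at the vertices of $T$, and $0$ at all other vertices. Put
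$$
X:=\|\chi\nabla w\|_{L_2(\omega)},\qquad Y:=h_T^{-1}\|w\|_{L_2(\omega)},\qquad Z:=2^kh_T^{-1}|T|^{1/2}\epsilon.
$$
From $v-u_\cF=e-(u-v)$, and \eqref{bdry} in the first case, we have
\begin{equation}\label{Y}
Y\lesssim h_T^{-1}|T|^{1/2}(\mo(e,B_T)+\epsilon).
\end{equation}
In both cases $\chi^2w$ vanishes at $\partial\Omega$ and outside $\omega$. So its Lagrange interpolant $\psi$ of degree $p$ w.r.t.\ $\cF$ is in $V(\cF)$, and it is supported in $\omega$.

Let $t\subset\omega$, and $\chi_t:=\max_t\chi$. On $t$, the polynomial $\chi_t^2w$ is reproduced by interpolation, and $|\chi^2-\chi_t^2|\lesssim\chi_th_t/h_T$.
By the equivalence of norms on polynomial spaces, we find that
\begin{equation}\label{super}
\|\nabla(\chi^2w-\psi)\|_{L_2(t)}\lesssim h_T^{-1}\chi_t\|w\|_{L_2(t)},\qquad\chi_t\|\nabla w\|_{L_2(t)}\lesssim\|\chi\nabla w\|_{L_2(t)}.
\end{equation}
Consequently, $\|\nabla\psi\|_{L_2(\omega)}\lesssim X+Y$ and $|\langle\nabla w,\nabla(\chi^2w-\psi)\rangle|\lesssim XY$.
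Galerkin orthogonality and \eqref{parts} show that
$$
|\langle\nabla w,\nabla\psi\rangle|=|\langle\nabla(u-v),\nabla\psi\rangle|\lesssim Z(X+Y).
$$
Therefore
$$
X^2=\langle\nabla w,\nabla(\chi^2w)\rangle-2\langle\chi\nabla w,w\nabla\chi\rangle\lesssim XY+Z(X+Y),
$$
and so $X\lesssim Y+Z$.

For $t\subset T$, inverse inequalities give $|\eta(t)-\eta(v,t)|\lesssim h_t|t|^{-1/2}\|\nabla w\|_{L_2(\omega_\cF(t))}$.
Each $t'\subset\omega_\cF(t)$ touches $T$, so that $\chi_{t'}=1$.
Using \eqref{eff} and the second estimate in \eqref{super}, we arrive at
$$
\bar\eta(T)\lesssim\epsilon+2^{-k}h_T|T|^{-1/2}X.
$$
Inserting $X\lesssim Y+Z$ and \eqref{Y} completes the proof.
\end{proof}

The following proposition is the only place where $k$ has to be sufficiently large.

\begin{proposition}\label{key}
There is a $k_0$, depending only on $\cT_0$, $p$ and $\gamma$, such that the following holds for $k\geq k_0$ and $\theta\in(0,1]$.
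Let $\eta>0$, and let $\hat T\in\cT$ contain a $t\in\cF$ with $h_t^{-\gamma}\eta(t)\geq\theta\eta$.
Then there is a $T\in\cT$ with
\begin{equation}\label{near}
h_T+\dist(T,\hat T)\lss h_{\hat T},
\end{equation}
such that for every $v$ that is admissible for $T$,
\begin{equation}\label{cause}
\eta\lss h_T^{-\gamma}\err(v,T).
\end{equation}
\end{proposition}

\begin{proof}
For $T\in\cT$, let $\lambda(T):=1+|x_T-x_{\hat T}|/h_{\hat T}$. By \eqref{lip},
\begin{equation}\label{hlambda}
h_T\lesssim\lambda(T)h_{\hat T}.
\end{equation}
We select $T$ as a maximizer of $\lambda(T)^{-\beta}\bar\eta(T)$.
For any $T'\in\cT$, \eqref{hlambda} and \eqref{lip} give
$$
\frac{\lambda(T')}{\lambda(T)}\leq1+\frac{|x_T-x_{T'}|}{\lambda(T)h_{\hat T}}\lesssim\frac{R_T+\dist(x_T,T')}{R_T},
$$
whereas $\bar\eta(T')\leq(\lambda(T')/\lambda(T))^\beta\bar\eta(T)$.
So Proposition~\ref{dual} shows that $\mo(e,B_T)\lesssim2^{(1-\sigma)k}\bar\eta(T)$.
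By Lemma~\ref{local}, for some $C$ that is independent of $k$ and $\theta$,
$$
\bar\eta(T)\leq C\err(v,T)+C2^{-\sigma k}\bar\eta(T).
$$
Taking $k_0$ such that $C2^{-\sigma k_0}\leq\frac12$, we conclude that $\bar\eta(T)\leq2C\err(v,T)$.

The assumption on $\hat T$, the maximality of $T$, and \eqref{hlambda} yield
$$
h_{\hat T}^\gamma\eta\lss\bar\eta(\hat T)\leq\lambda(T)^{-\beta}\bar\eta(T)\leq\lambda(T)^{-\beta}h_T^\gamma\eta\lesssim\lambda(T)^{\gamma-\beta}h_{\hat T}^\gamma\eta.
$$
Since $\beta>\gamma$, it follows that $\lambda(T)\lss1$, which gives \eqref{near}.
The same chain of inequalities then shows that $h_T^\gamma\eta\lss h_{\hat T}^\gamma\eta\lss\bar\eta(T)$, which gives \eqref{cause}.
\end{proof}

\section{Instance optimality}\label{Sproof}
From here on, let $k\geq k_0$. Theorem~\ref{main} will follow from three applications of Proposition~\ref{key}, with $v$ being an earlier iterate, a best approximation, and the zero function.

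\begin{lemma}\label{mono}
For $j\leq\ell$, it holds that $\eta_\ell\lss\eta_j$.
\end{lemma}

\begin{proof}
Let $\eta_\ell>0$, and let $T\in\cT_\ell$ be given by Proposition~\ref{key} for some $\hat T\in\cM_\ell$.
By Lemma~\ref{lemk}, $u_j$ is admissible for $T$.
Proposition~\ref{reliable}(a) gives $\mo(u-u_j,B_T)\lesssim h_T^\gamma\eta_j$.
Each $t\in\cT_\ell^{[k]}$ lies in some $t'\in\cT_j^{[k]}$.
By Proposition~\ref{reliable}(b), the variation of $u-u_j$ on $t$ is $\lesssim h_t^\alpha h_{t'}^{\gamma-\alpha}\eta_j\leq h_t^\gamma\eta_j$.
Furthermore, $h_t^2\|f+\Delta u_j\|_{L_\infty(t)}\leq h_t^2h_{t'}^{\gamma-2}\eta_j\leq h_t^\gamma\eta_j$.
So $\err(u_j,T)\lesssim h_T^\gamma\eta_j$, and \eqref{cause} gives the statement.
\end{proof}

\begin{lemma}\label{count}
There are constants $C_1,C_2\lss1$ such that for all $\cT_*\in\TT$ and $\ell\in\N_0$ the following holds.
If $\eta_j>C_1\cE(\cT_*)$ for all $j\leq\ell$, then
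$$
\#\cT_{\ell+1}-\#\cT_0\leq C_2(\#\cT_*-\#\cT_0).
$$
\end{lemma}

\begin{proof}
Let $v_*\in V(\cT_*)$ be a best approximation to $u$ in $\|\cdot\|_{(\gamma)}$, and let $\mathcal N$ be the set of the proper ancestors of the simplices from $\cT_*$.
Then $\#\mathcal N=\#\cT_*-\#\cT_0$. Any simplex of the forest that is not in $\mathcal N$ lies inside a simplex from $\cT_*$.

Let $j\leq\ell$ and $\hat T\in\cM_j$, and let $T\in\cT_j$ be given by Proposition~\ref{key}.
Suppose that no block from $\cT_j$ that touches $T$ is in $\mathcal N$.
Then $v_*$ is admissible for $T$, and each $t\subset\omega_{\cT_j}(T)$ lies inside a simplex from $\cT_*$. Hence $\err(v_*,T)\lesssim h_T^\gamma\cE(\cT_*)$.
By \eqref{cause} we get $\eta_j\lss\cE(\cT_*)$, and we define $C_1$ as the constant in this inequality. This contradicts the assumption.

So some $T'\in\cT_j\cap\mathcal N$ touches $T$, and $h_{T'}+\dist(T',\hat T)\lss h_{\hat T}$ by \eqref{near}.
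If $\gen(T')>\gen(\hat T)$, then we replace $T'$ by its ancestor of generation $\gen(\hat T)$, which is also in $\mathcal N$.
In this way, to each marked block $\hat T$ we have assigned a $T'\in\mathcal N$ with
$$
h_{\hat T}\leq h_{T'}\lss h_{\hat T},\qquad\dist(T',\hat T)\lss h_{\hat T}.
$$
Simplices of equal generation are shape regular and have disjoint interiors. So for a given $T'$, the number of simplices $\hat T$ in the whole forest that satisfy these inequalities is $\lss1$.
A marked block is bisected, and so it is never marked again.
We conclude that $\sum_{j\leq\ell}\#\cM_j\lss\#\mathcal N$, and (b3) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\eta_\ell>0$, since otherwise $u_\ell=u$ by Proposition~\ref{reliable}.
Put $c:=1/C_2$, and let $\cT_*$ be a partition with $\#\cT_*-\#\cT_0\leq c(\#\cT_\ell-\#\cT_0)$ and $\cE(\cT_*)=E_\ell$.
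If $\eta_j>C_1E_\ell$ for all $j\leq\ell$, then Lemma~\ref{count} would give $\#\cT_{\ell+1}\leq\#\cT_\ell$, which is false.
So $\eta_j\leq C_1E_\ell$ for some $j\leq\ell$, and Lemma~\ref{mono} shows that
$$
\eta_\ell\lss E_\ell.
$$
Now \eqref{mainH} and the second estimate in \eqref{mainI} follow from Proposition~\ref{reliable}.

It remains to bound the logarithm in Proposition~\ref{reliable}(c) for $\gamma=0$.
Let $j<\ell$ and $\hat T\in\cM_j$. We apply Proposition~\ref{key} with $v=0$.
From $|u|_{C^\alpha(\R^n)}\lesssim\|f\|_{L_\infty(\Omega)}$ we have $\err(0,T)\lesssim h_T^\alpha\|f\|_{L_\infty(\Omega)}$, and so
$$
\eta_\ell\lss\eta_j\lss h_{\hat T}^\alpha\|f\|_{L_\infty(\Omega)}.
$$
By (b2), each block from $\cT_\ell\setminus\cT_0$ is at most one generation finer than some block that has been marked.
With Lemma~\ref{lemk}, we infer that $\min(1,\eta_\ell/\|f\|_{L_\infty(\Omega)})\lss h_t^\alpha$ for all $t\in\cT_\ell^{[k]}$. Therefore
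$$
\|u-u_\ell\|_{L_\infty(\Omega)}\lss\eta_\ell\log\big(2+\|f\|_{L_\infty(\Omega)}/\eta_\ell\big).
$$
The right-hand side is an increasing function of $\eta_\ell$, so that the first estimate in \eqref{mainI} follows from $\eta_\ell\lss E_\ell$.
\end{proof}

\begin{remark}
Propositions~\ref{reliable} and \ref{key} also give an a priori result on non-convex polytopes.
For any $\cT\in\TT$, $k\geq k_0$ and $\cF=\cT^{[k]}$, taking $\theta=1$ and $v\in V(\cF)$ in \eqref{cause} shows that $\eta\lss\cE(\cF)$.
So $\|u-u_\cF\|_{(\gamma)}\lss\cE(\cF)$ for $\gamma>0$, and for $\gamma=0$ the same holds with an additional factor $1+|\log\min_th_t|$.
\end{remark}

\section{Conclusion}
A fixed number of additional levels reduces the pollution in the pointwise indicators to a relative perturbation that can be absorbed.
As a result, maximum marking followed by the bisection of blocks is instance optimal in H\"older norms of small order, and up to one logarithm in the maximum norm.

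Some questions are left open. We did not quantify $k_0$, and we do not know whether the theorem holds for $k=0$.
We considered Poisson's equation with exact Galerkin solutions. Optimality refers to the number of unknowns, and we made no statement about the computational cost.

\appendix
\section{Decay of the dual solution}\label{Sdecay}
The following estimates were needed to sum the terms in \eqref{blocksum}.
The factor $2^{-\alpha j}$ is due to the vanishing moment of $\phi$. About the domain, apart from (r1)--(r3), we only use that $\Sigma$ has codimension two.

\begin{proposition}\label{decay}
Let $\phi$ be supported in $B=B(x,R)$, with $\int_B\phi=0$ and $\|\phi\|_{L_2(B)}=|B|^{-1/2}$. Let $z\in H^1_0(\Omega)$ solve $-\Delta z=\phi$ in $\Omega$, and let $\varrho$, $\delta$, $W$ and $A_j$ be as in \eqref{weights}--\eqref{defW}.
Then for $j\in\N_0$ and $\rho:=2^jR$,
$$
\|\delta^{\sigma-1}\|_{L_2(A_j)}\lesssim\rho^{n/2-1+\sigma},\qquad\|W\|_{L_2(A_j)}\lesssim2^{-\alpha j}\rho^{1-n/2-\sigma}.
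$$
\end{proposition}

\begin{proof}
We may assume that $A_j\neq\emptyset$, so that $\rho\lesssim1$. Thanks to the vanishing moment,
\begin{equation}\label{moment}
|\langle\nabla z,\nabla w\rangle|=\Big|\int_B\phi\,(w-w_B)\Big|\leq\mo(w,B)\quad(w\in H^1_0(\Omega)).
\end{equation}
Taking $w=z$, Poincar\'e's inequality gives $\|\nabla z\|_{L_2(\Omega)}\lesssim R^{1-n/2}$.

For $2R\leq r\lesssim1$, let $G:=\nabla z$ outside $B(x,r)$, and $G:=0$ inside.
Let $w\in H^1_0(\Omega)$ solve $\langle\nabla w,\nabla v\rangle=\langle G,\nabla v\rangle$ $(v\in H^1_0(\Omega))$.
Then $\|\nabla w\|_{L_2(\Omega)}\leq\|G\|_{L_2(\Omega)}$, and $w$ is harmonic in $\Omega\cap B(x,r)$.
By \eqref{moment}, (r1) and Poincar\'e's inequality,
$$
\|G\|_{L_2(\Omega)}^2=\langle\nabla w,\nabla z\rangle\lesssim(R/r)^\alpha\mo(w,B(x,r))\lesssim(R/r)^\alpha r^{1-n/2}\|G\|_{L_2(\Omega)}.
$$
So
\begin{equation}\label{far}
\|\nabla z\|_{L_2(\Omega\setminus B(x,r))}\lesssim(R/r)^\alpha r^{1-n/2}.
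\end{equation}

We cover $A_j$ by a bounded number of balls $D$ with radius $\rho/16$ and center in $A_j$. On $4D$ we have $\frac34\rho\leq\varrho\leq\frac94\rho$.
For $j\geq3$, the ball $4D$ does not meet $B(x,\rho/2)\supset B$, and we apply \eqref{far}. For $j\leq2$ we apply the global bounds for $\nabla z$ and $\phi$. In both cases,
\begin{equation}\label{Q}
\|\nabla z\|_{L_2(4D)}+\rho\|\phi\|_{L_2(4D)}\lesssim Q:=2^{-\alpha j}\rho^{1-n/2}.
\end{equation}

The set $\Sigma$ is contained in finitely many affine subspaces of codimension two. Hence
\begin{equation}\label{codim}
\int_{4D}\delta^{-a}\lesssim\rho^{n-a}\quad\text{for any fixed }a\in[0,2).
\end{equation}
Taking $a=2-2\sigma$ proves the first statement.

Recall that $\sigma+\frac1q=\frac12$. H\"older's inequality, \eqref{codim} with $a=1$, (r2) and \eqref{Q} give
\begin{equation}\label{first}
\|\delta^{-\sigma}\nabla z\|_{L_2(2D)}\leq\|\delta^{-1}\|_{L_1(2D)}^{\sigma}\|\nabla z\|_{L_q(2D)}\lesssim\rho^{(n-1)\sigma}\rho^{-n\sigma}Q=\rho^{-\sigma}Q.
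\end{equation}

Finally, let $c_1:=\min(c_0,\frac1{100})$.
Since $\delta$ is $1$-Lipschitz and positive on $\Omega$, Vitali's lemma provides a cover of $D\cap\Omega$ by balls $B_i=B(y_i,c_1\delta(y_i))$ with $y_i\in D\cap\Omega$, such that the balls $2B_i$ have bounded overlap.
These balls lie in $2D$, and $\delta\eqsim\delta(y_i)$ on $2B_i$.
We apply (r3) on each $B_i$, multiply by $\delta(y_i)^{1-\sigma}$, and sum the squares. Using \eqref{Q} and \eqref{first}, we obtain
$$
\|\delta^{1-\sigma}D^2z\|_{L_2(D\cap\Omega)}\lesssim\|\delta^{-\sigma}\nabla z\|_{L_2(2D)}+\rho^{1-\sigma}\|\phi\|_{L_2(2D)}\lesssim\rho^{-\sigma}Q.
$$
Together with \eqref{first}, this proves the second statement.
\end{proof}

\end{document}
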